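\documentclass[letterpaper,11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Tight bounds for $k$-server against weak adversaries\\
on trees of polynomial aspect ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $(h,k)$-server problem, an online algorithm with $k$ servers competes
with an offline algorithm that has only $h\le k$. Bienkowski, Byrka, Coester and
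Je\.z (2020) constructed a tree on which the competitive ratio is
$\Omega(\log\log h)$ however large $k$ is. Their work left an exponential gap
for randomized algorithms and a doubly exponential gap for deterministic ones.

We close both gaps for trees whose aspect ratio is polynomial in $h$. For every
$k\ge(1+\epsilon)h$, the worst-case ratio on such trees is $\Theta(\log h)$, with
or without randomization. Our main contribution is a deterministic algorithm of
ratio $O_\epsilon(\log\min\{n,\Delta\})$ on every tree metric with $n$ points and
aspect ratio $\Delta$. It also follows that the infinite server problem on trees
has ratio $\Theta(\log\Delta)$. The upper and the lower bound are derived from
one lemma, which turns an online dual solution into an offline one.
\end{abstract}

\section{Introduction}

In the $k$-server problem of Manasse, McGeoch and Sleator~\cite{MMS90}, $k$
servers occupy points of a metric space $(X,d)$. Requests $r_1,r_2,\ldots\in X$
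arrive one at a time, and some server must reach each request before the next is
revealed. An algorithm pays the total distance that its servers travel.

\subsection{From Paging to General Metrics}

On uniform metrics the problem is paging, whose competitive ratio is $k$ for
deterministic algorithms~\cite{ST85} and $\Theta(\log k)$ for randomized
ones~\cite{FKLMSY91}. The deterministic ratio was known to be $k$ on
trees~\cite{CL91} and at most $2k-1$ in general~\cite{KP95}, and a recent preprint
proves that it is $k$ in general~\cite{CKZ26}. For randomized algorithms, Bubeck
et al.~\cite{BCLLM18} obtained $O(\log^2k)$ on hierarchically separated trees
(HSTs). Bubeck, Coester and Rabani~\cite{BCR23} showed that some metrics require
$\Omega(\log^2k)$, and a recent preprint matches this on all
metrics~\cite{OpenAI26}.

\subsection{Weak Adversaries}

In the \emph{$(h,k)$-server problem}, the online algorithm is compared with the
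best solution that uses $h\le k$ servers~\cite{Kou99}. We write $\cD_X(h,k)$ and
$\cR_X(h,k)$ for the optimal deterministic and randomized ratios on $X$. If
$k\ge(1+\epsilon)h$, these are bounded independently of $h$ on uniform
metrics~\cite{ST85}, weighted stars~\cite{Young94} and trees of bounded
depth~\cite{BEJK19}. The deterministic bound of~\cite{BEJK19} is exponential in
the depth, while fractional algorithms achieve a bound linear in the
depth~\cite{BCLLM18,BGMN19}. Neither helps directly on a long path. Embedding into
HSTs~\cite{FRT04} costs a further logarithmic factor and needs randomization.

Coester, Koutsoupias and Lazos~\cite{CKL17} related the regime $k\to\infty$ to the
\emph{$\infty$-server problem}, in which infinitely many servers start at one
point, and proved a lower bound of $3.146$. The work closest to ours is that of
Bienkowski, Byrka, Coester and Je\.z~\cite{BBCJ20}. They gave a tree on which
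$\cR_X(h,k)=\Omega(\log\log h)$ for all $k$, and deduced that the $\infty$-server
problem has no constant ratio. They left open the true rate of growth, and
whether deterministic algorithms do substantially worse than randomized ones.

\subsection{Our Results}

The \emph{aspect ratio} $\Delta$ of a metric is the supremum of the ratios between
its nonzero distances. We answer both questions for trees with $\Delta=h^{O(1)}$.

\begin{theorem}\label{thm:main}
Let $h\ge2$ and $0<\epsilon\le1$.
\begin{enumerate}
\item[(i)] Let $X$ be any tree metric with $n$ points and aspect ratio $\Delta$,
one of which may be infinite. For all $k\ge(1+\epsilon)h$,
\[
\cD_X(h,k)=O\big(\epsilon^{-4}\log(2\min\{n,\Delta\})\big).
\]
No additive constant is needed if all servers start at one point.
\item[(ii)] There is a tree metric $X$ of aspect ratio at most $h$ such that
$\cR_X(h,k)=\Omega(\log h)$ for all $k\ge h$.
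\end{enumerate}
Hence, for fixed $\epsilon$ and $c\ge1$ and every $k\ge(1+\epsilon)h$, the
worst-case ratio on trees of aspect ratio at most $h^c$ is $\Theta(\log h)$, for
deterministic and for randomized algorithms.
\end{theorem}

Gluing the trees of part (ii) at their roots gives a single tree for all $h$, as
in~\cite{BBCJ20}. Part (i) shows that no tree of polynomial size or aspect ratio
gives a better lower bound, even against deterministic algorithms with just
$(1+\epsilon)h$ servers. It does not give $O(\log h)$ on trees for which both $n$
and $\Delta$ are superpolynomial in $h$, and we leave that case open. The
algorithm is obtained from duality, and we make no claim about its running time.

\begin{corollary}\label{cor:infty}
For $\Delta\ge2$, the worst-case ratio of the $\infty$-server problem on trees of
aspect ratio at most $\Delta$ is $\Theta(\log\Delta)$, for deterministic and for
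randomized algorithms.
\end{corollary}

Both parts of Theorem~\ref{thm:main} rest on Lemma~\ref{lem:main}, which assigns a
virtual time to most requests. Virtual time is a dual certificate for the offline
optimum, and this gives (i). It also turns the requests into points of a plane.
There we apply the matching lower bound construction of Ajtai, Koml\'os and
Tusn\'ady~\cite{AKT84} to obtain a cheap offline solution, and this gives (ii). A
related cancellation between scales underlies the lower bound of Peserico and
Scquizzato for online matching on the line~\cite{PS23}. Our last step, which nests
a construction so that outer levels move groups of servers, follows the idea
of~\cite{BBCJ20}.

\subsection{Preliminaries}

We write $\OPT_h(\sigma)$ for the optimal cost of serving $\sigma$ with $h$
servers. An algorithm is \emph{$\rho$-competitive} if its expected cost is at most
$\rho\cdot\OPT_h(\sigma)$ plus a constant, and \emph{strictly} so if the constant
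is $0$. Any algorithm can be made \emph{lazy} at no extra cost, so that it moves
only one server per request, and only to the request~\cite{MMS90}.

A \emph{tree metric} is a set $X$ of vertices of an edge-weighted tree. We regard
edges as line segments. All servers start at a root $o\in X$, and $|y|=d(o,y)$ is
the \emph{depth} of a point $y$. Other starting positions affect only the additive
constant. For finitely supported $q\colon X\to\mathbb R$ with $\sum_zq(z)=0$, let
$\|q\|$ be the maximum of $\ip qf=\sum_zq(z)f(z)$ over $1$-Lipschitz $f$. This is
the cost of transporting the negative part of $q$ to the positive part. A
\emph{fractional} algorithm maintains a mass distribution $x_t$ with
$x_t(r_t)\ge1$ and pays $\sum_t\|x_t-x_{t-1}\|$.

A \emph{price process} is defined on a finite probability space with a filtration
$(\cF_t)$. It consists of adapted requests $r_1,\dots,r_m$ and adapted
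$1$-Lipschitz functions $V_1,\dots,V_m\colon X\to\mathbb R$, with $V_{m+1}=0$,
whose \emph{drift}
\[
\alpha_t=V_t-\E[V_{t+1}\mid\cF_t]
\]
is nonnegative everywhere. One may think of $V_t(z)$ as the value of having a
server at $z$ in round~$t$.

The letters $C$ and $c$ denote positive absolute constants that may change from
line to line.

\section{Proof of the main lemma}

\begin{lemma}\label{lem:main}
Let $X$ be a finite tree metric with $n\ge2$ points, all at distance at least
$2^{10}$ from each other, and let $L=\log_2(2\min\{n,\Delta\})$. Consider a price
process with $\alpha_t\le1$. Let $0<\delta\le1/10$ and $\lambda\ge CL/\delta^3$.
One can call some rounds \emph{good} and assign labels $u_t$ so that:
\begin{enumerate}
\item[(a)] $\Pr[t\text{ is good}\mid\cF_t]\ge1-\delta$.
\item[(b)] If $t<t'$ are good, then
$u_t-u_{t'}\ge(1-4\delta)\,\alpha_t(r_t)-C\lambda\,d(r_t,r_{t'})$.
\item[(c)] If $t$ is good, then
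$(1-4\delta)\,\alpha_t(r_t)\le u_t\le\sum_{\tau=1}^m\alpha_\tau(o)+\lambda|r_t|$.
\end{enumerate}
The label $u_t$, and whether $t$ is good, depend only on $r_t$, on
$\alpha_t,\dots,\alpha_m$, and on a random order of $X$ that is independent of the
price process.
\end{lemma}

The label $u_t$ is the future drift seen by an observer who starts at $r_t$ and
slowly passes to coarser and coarser scales. Properties (b) and (c) ask for
control of its derivatives in time and space. Each scale perturbs these
derivatives by about $1/\sqrt\lambda$. The perturbations are nearly martingale
differences, so their variances add up, and $\lambda=O(L)$ suffices. The following
estimate makes this precise.

\begin{lemma}\label{lem:mart}
Let $q_t,\dots,q_m$ be adapted functions on $X$, each with sum zero, and let
$q_{t-1}=0$. Suppose that $\sum_\tau\|q_\tau-q_{\tau-1}\|\le B$ and
$\sum_\tau\|q_\tau\|\,|\ip{q_\tau}{\alpha_\tau}|\le B'$ always hold. Then
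\[
\E\Big[\max_T\Big(\sum_{\tau=t}^T\ip{q_\tau}{\alpha_\tau}\Big)^2\,\Big|\,\cF_t\Big]
\le C(B^2+B').
\]
\end{lemma}

\begin{proof}
Put $v_\tau=\ip{q_\tau}{V_\tau}$, $w_\tau=\ip{q_\tau}{V_{\tau+1}}$ and
$\bar w_\tau=\E[w_\tau\mid\cF_\tau]=v_\tau-\ip{q_\tau}{\alpha_\tau}$. All three are
at most $\|q_\tau\|\le B$ in absolute value, and
$|v_\tau-w_{\tau-1}|\le\|q_\tau-q_{\tau-1}\|$. We have
\[
\sum_{\tau=t}^T\ip{q_\tau}{\alpha_\tau}
=\sum_{\tau=t}^T(w_\tau-\bar w_\tau)+\sum_{\tau=t}^T(v_\tau-w_{\tau-1})-w_T .
\]
The last two terms total at most $2B$ in absolute value. The first is a martingale
whose final second moment is the expectation of
\[
\sum_\tau(w_\tau^2-\bar w_\tau^2)
=w_m^2+\sum_\tau(w_{\tau-1}^2-v_\tau^2)+\sum_\tau(v_\tau^2-\bar w_\tau^2)
\le3B^2+2B'.
\]
Doob's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
\textbf{Cells.}
A \emph{cell} is a pair $Q=(j,v)$, where $j\ge0$ is an integer and the
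\emph{anchor} $v$ is a point of the tree whose depth is a multiple of $2^j$. As
in~\cite{CKR04,FRT04}, order $X$ uniformly at random. Let $\rep(Q)$ be the first
point of $X$ within distance $2^{j+6}$ of $v$. If $v=o$ or there is no such point,
let $\rep(Q)=o$ instead. We write $\alpha_\tau(Q)=\alpha_\tau(\rep(Q))$.

Fix $z\in X$. For $i\ge0$, let $\cQ_i$ be the set of cells $(j,v)$ such that
$i-1\le j\le i+2$ and $v$ is an ancestor of $z$ (possibly $z$ itself) within
distance $2^{i+4}$. This set has $O(1)$ elements and meets $\cQ_{i+1}$. Its
representatives lie within distance $2^{i+9}$ of $z$. Call $i$ \emph{quiet} if
these representatives all coincide, and let $K$ be the number of non-quiet $i$. We
claim that
\begin{equation}\label{eq:K}
\E K\le CL.
\end{equation}
If $2^{i-1}>|z|$, all anchors in $\cQ_i$ equal $o$, so $i$ is quiet. At most six
other indices satisfy $2^{i+4}\ge|z|$. For the remaining ones no anchor is $o$, and
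$i$ is quiet if the first point of $X$ within distance $2^{i+9}$ of $z$ lies within
distance $2^i$. Let $N_i$ count the points of $X$ within distance $2^i$ of $z$.
Such an $i$ is then non-quiet with probability at most
$1-N_i/N_{i+9}\le\ln(N_{i+9}/N_i)$. These bounds sum to at most $9\ln n$, and only
$O(\log2\Delta)$ of them are nonzero. This proves~\eqref{eq:K}.

\medskip\noindent\textbf{Walkers.}
Fix a smooth $\varphi\ge0$ supported in $[-1,1]$ with
$\sum_{l\in\mathbb Z}\varphi(\cdot-l)=1$. A \emph{walker} stays at a fixed point
$y$, of depth $x$, and has an \emph{age} $s\ge1$. For integers $j\ge0$ and $l$, it
gives weight
\[
\varphi(\log_2s-j)\,\varphi(2^{-j}x-2-l)
\]
to the cell $(j,v)$, where $v$ is the ancestor of $y$ at depth $\max\{0,l2^j\}$.
Let $\omega_Q(x,s)$ be the total weight of $Q$. The weights sum to $1$. In round
$\tau$ the age increases by $c_\tau(x,s)/\lambda\le1/\lambda$, where
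\[
c_\tau(x,s)=\sum_Q\omega_Q(x,s)\,\alpha_\tau(Q).
\]
The \emph{stage} of the walker is $\lfloor\log_2s\rfloor$, and its \emph{final age}
is its age after round $m$.

A nonzero weight requires $s/2<2^j<2s$ and $x-3\cdot2^j<l2^j<x-2^j$. This has four
consequences.
\begin{enumerate}
\item[(W1)] A walker at an ancestor of $z$ within distance $2^{i+1}$, of age in
$[2^{i-1},2^{i+2}]$, uses only cells of $\cQ_i$. In this range the first
derivatives of $\omega_Q$ are $O(2^{-i})$ and the second derivatives are
$O(4^{-i})$.
\item[(W2)] Walkers at the same point never overtake each other, as
$|\partial_sc_\tau|\le C\le\lambda$.
\item[(W3)] A walker at $z\in X$ of age $1$ has $c_\tau=\alpha_\tau(z)$.
\item[(W4)] A walker at $z$ of age at least $|z|$ has $c_\tau=\alpha_\tau(o)$.
\end{enumerate}

\noindent\textbf{Labels and good rounds.}
Fix $t$ and put $z=r_t$. \emph{Token $t$} is the walker at $z$ that has age $1$
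before round $t$. Let $s_\tau$ and $i_\tau$ be its age and stage before round
$\tau$, and let $\bar\alpha_\tau=c_\tau(|z|,s_\tau)$. We define
\[
u_t=\lambda(s_{m+1}-1).
\]
The upper bound in (c) follows from (W4).

Let $a_\tau=\partial_sc_\tau/\lambda$ and $a'_\tau=-\partial_xc_\tau/\lambda$, both
evaluated at $(|z|,s_\tau)$. The sensitivities of the age to the initial age and to
the position are
\[
J_t=1,\quad J_{\tau+1}=(1+a_\tau)J_\tau,\qquad\qquad
Z_t=0,\quad Z_{\tau+1}=(1+a_\tau)Z_\tau+a'_\tau .
\]
Let $\eta\in(0,1]$ be an absolute constant, to be fixed below. Round $t$ is
\emph{good} if, for all $\tau\in[t,m]$,
\begin{align}
\Big|\sum_{\tau'=t}^\tau\big(\alpha_{\tau'}(Q)-\bar\alpha_{\tau'}\big)\Big|
&\le\eta\lambda2^i\quad\text{for all $i\ge i_\tau$ and $Q\in\cQ_i$},\label{eq:G1}\\
|J_{\tau+1}-1|\le\delta\quad\text{and}\quad|Z_{\tau+1}|&\le\delta.\label{eq:G2}
\end{align}
Let $\tau^*$ be the first round in which one of these conditions fails, or $m$ if
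none does. By~\eqref{eq:G1} and $\alpha\le1$,
\begin{equation}\label{eq:clock}
\sum_{t\le\tau\le\tau^*,\ i_\tau\le i}\alpha_\tau(Q)\le4\lambda2^i
\qquad\text{for all $i$ and $Q\in\cQ_i$}.
\end{equation}

\noindent\textbf{Property (a).}
Condition on $\cF_t$ and on the order of $X$. We apply Lemma~\ref{lem:mart} to
several sequences $q_\tau$, all set to zero after round $\tau^*$.

The increments of $J$ and $Z$ equal $\ip{q_\tau}{\alpha_\tau}$ for
\[
q_\tau=\frac1\lambda\sum_QJ_\tau\,\partial_s\omega_Q\,\one_{\rep(Q)}
\qquad\text{and}\qquad
q_\tau=\frac1\lambda\sum_Q(Z_\tau\,\partial_s\omega_Q-\partial_x\omega_Q)\,\one_{\rep(Q)},
\]
respectively. The coefficients sum to zero, so $q_\tau=0$ in quiet stages. In any
stage $i$, (W1) and~\eqref{eq:clock} give
$\sum_\tau|\ip{q_\tau}{\alpha_\tau}|\le C$, so $J$ and $Z$ have total variation
$O(1)$ there. Hence the coefficients have size and total variation
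$O(2^{-i}/\lambda)$ during the stage. The representatives are within distance
$2^{i+10}$ of each other. A non-quiet stage therefore contributes $O(1/\lambda)$ to
both sums in Lemma~\ref{lem:mart}, including the jumps of $q$ at its two ends. We
may take $B=B'=CK/\lambda$. Thus~\eqref{eq:G2} is violated in round $\tau^*$ with
probability at most $CK/(\delta^2\lambda)$, a bound that is trivial if
$K>\lambda$.

For~\eqref{eq:G1}, fix $i$ and $Q\in\cQ_i$. While $i_\tau\le i$, let
\[
q_\tau=\frac1{\lambda2^i}\Big(\one_{\rep(Q)}-\sum_{Q'}\omega_{Q'}(|z|,s_\tau)\,\one_{\rep(Q')}\Big),
\]
and let $q_\tau=0$ afterwards. Let $K_i\le2$ be the sum of $2^{i'-i}$ over the
non-quiet $i'\le i$. Consecutive sets $\cQ_{i'}$ intersect, so
$\|q_t\|\le CK_i/\lambda$. Until it is set to zero, $q_\tau$ is constant in quiet
stages and has variation $O(2^{i'-i}/\lambda)$ in a non-quiet stage $i'$. Moreover,
$\sum_\tau|\ip{q_\tau}{\alpha_\tau}|\le C$ by~\eqref{eq:clock}. We may take
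$B=B'=CK_i/\lambda$, so the condition for $(i,Q)$ is violated in round $\tau^*$
with probability at most $CK_i/(\eta^2\lambda)$.

Since $\sum_iK_i\le2K$, round $t$ fails to be good with probability at most
$CK/(\delta^2\lambda)$. Averaging over the order with~\eqref{eq:K} gives (a).

\medskip\noindent\textbf{Stability.}
We next show that there is an absolute constant $c_0\in(0,1/8)$ with the following
property. Let $t$ be good. Suppose that, before some round $\tau\in[t,m+1]$, a
walker at the ancestor of $z$ at distance $\ell$ has age $s_\tau+g$, where
$b:=\ell+|g|\le c_0s_\tau$. Then its lead $g_{m+1}$ over token $t$ at the end
satisfies
\begin{equation}\label{eq:stab}
|g_{m+1}-g|\le3\delta b+Cb^2/s_\tau\le b.
\end{equation}
Let $g_{\tau'}$ be the lead before round $\tau'$. As long as $|g_{\tau'}|\le2b$,
(W1) and Taylor's formula give
\[
g_{\tau'+1}=(1+a_{\tau'})g_{\tau'}+a'_{\tau'}\ell+e_{\tau'},\qquad
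|e_{\tau'}|\le\frac{Cb^2}{\lambda4^i}\sum_{Q\in\cQ_i}\alpha_{\tau'}(Q),
\]
where $i=i_{\tau'}$. By~\eqref{eq:clock}, the errors sum to at most
$Cb^2\sum_{i\ge i_\tau}2^{-i}\le Cb^2/s_\tau$. The quantity
$(g_{\tau'}-\ell Z_{\tau'})/J_{\tau'}$ changes by exactly $e_{\tau'}/J_{\tau'+1}$
in round $\tau'$. With~\eqref{eq:G2}, this yields
$|g_{\tau'+1}-g|\le3\delta b+Cb^2/s_\tau$. For small $c_0$ this is at most $b$, so
the condition $|g_{\tau'}|\le2b$ persists. This proves~\eqref{eq:stab}. Note that
$c_0$ does not depend on $\eta$.

\medskip\noindent\textbf{Requests at the same point.}
Let $t$ be good, and consider the walker at $z$ that has age $1$ before round
$t+1$. By (W3), it lags behind token $t$ by $\alpha_t(z)/\lambda\le1/\lambda$.
By~\eqref{eq:stab} and $\lambda\ge C/\delta$, its final lag is at least
$(1-4\delta)\alpha_t(z)/\lambda$. Its final age is at least $1$, and by (W2) it is
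at least that of every later token at $z$. This proves the lower bound in (c), and
(b) in the case $r_{t'}=r_t$.

\medskip\noindent\textbf{Requests at different points.}
Let $t<t'$ be good and $\ell=d(r_t,r_{t'})\ge2^{10}$. Since
$\alpha_t(r_t)\le1\le\lambda\ell$, it suffices to show that the final age of token
$t'$ exceeds that of token $t$ by at most $C\ell$. Put $R=\ell/c_0$. Let $W$ be the
walker at the lowest common ancestor of $r_t$ and $r_{t'}$ that has age $R+1$
before round $t$.

First, token $t'$ ends at most $\ell$ ahead of $W$. This is clear if it never
reaches age $R$. Otherwise, when it first does, it is no older than $W$. Now
apply~\eqref{eq:stab} to token $t'$ with $g=0$, and use (W2).

Second, $W$ ends at most $C\ell$ ahead of token $t$. Let $i$ be least with
$\eta2^i\ge R+1$. Let $\tau_1$ be the first index with $s_{\tau_1}\ge2^i$, or $m+1$
if there is none. We show by induction that the lead of $W$ before any round
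$\tau_2\le\tau_1$ is at most $C_1\eta2^i$, where $C_1$ does not depend on $\eta$.
We then fix $\eta=c_0/(C_1+1)$.

Let $\tau_0\le\tau_2$ be the last index at which the lead is at most $R$. In each
round $\tau\in[\tau_0,\tau_2)$ the lead lies in $[0,2^i]$, so the stage $i'$ of $W$
lies in $[i_\tau,i]$. As $W$ is older than $\ell$, it uses only cells of $\cQ_{i'}$
by (W1). Its lead grows by
$\lambda^{-1}\sum_Q\omega_Q\cdot(\alpha_\tau(Q)-\bar\alpha_\tau)$, where $\omega_Q$
are its weights. These weights have total variation $O(1)$ while $W$ is in stage
$i'$. Summation by parts and~\eqref{eq:G1} bound the growth during that stage by
$C\eta2^{i'}$. Summing over $i'\le i$ bounds the lead by
$R+C\eta2^i\le C_1\eta2^i$, which completes the induction.

As $2^i=O(\ell)$, we are done if $\tau_1=m+1$. Otherwise, by (W2), we may raise the
lead before round $\tau_1$ to exactly $C_1\eta2^i$. Then
$b\le c_02^i\le c_0s_{\tau_1}$, and~\eqref{eq:stab} bounds the final lead by
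$2c_02^i=O(\ell)$. This proves (b).
\end{proof}

\section{Proof of the upper bound}

We first obtain a fractional algorithm and then round it.

\begin{lemma}\label{lem:frac}
Let $X$ be a finite tree metric, let $m\ge1$ and $0<\delta\le1/10$, and let $L$ be
as in Lemma~\ref{lem:main}. There is a fractional online algorithm with total mass
$\kappa=h/(1-5\delta)$ whose cost on every $\sigma\in X^m$ is at most
$C\delta^{-3}L\cdot\OPT_h(\sigma)$.
\end{lemma}

\begin{proof}
Scale $X$ so that its minimum distance is $2^{10}$. The fractional algorithms form
a compact convex set, and the cost is convex on it. By the minimax theorem, it
suffices to prove the bound in expectation for a known distribution of $\sigma$.
Let $\cF_t$ be generated by $r_1,\dots,r_t$.

Dualize the constraints $x_t(r_t)\ge1$. By linear programming duality, there are
adapted prices $p_t\ge0$ such that the least expected online cost is
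$\E\sum_tp_t-\kappa U$. Here $U$ is the largest expected profit of a single online
server that starts at $o$, earns $p_t$ for being at $r_t$, and pays for its
movement. We have $U=\E V_1(o)$, where $V_{m+1}=0$ and
\[
V_t(z)=\max_{y\in X}\big\{\E[V_{t+1}(y)\mid\cF_t]+p_t\one[y=r_t]-d(z,y)\big\}.
\]
This is a price process with $\alpha_t(r_t)\ge p_t$, and $U=\E A$ for
$A=\sum_t\alpha_t(o)$. So the online cost is at most
\begin{equation}\label{eq:dual}
\E\sum_t\alpha_t(r_t)-\kappa\,\E A .
\end{equation}
We may assume that $\alpha_t\le1$. Indeed, split each round into many rounds with
the same request, interpolating linearly between $V_t$ and
$\E[V_{t+1}\mid\cF_t]$. This changes neither~\eqref{eq:dual} nor $\OPT_h$.

Apply Lemma~\ref{lem:main} with $\lambda=CL/\delta^3$. Consider one server of an
optimal offline solution, and the good requests that it serves. Add up (b) over
consecutive ones, and use (c) for the first and the last. This shows that
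$(1-4\delta)\sum\alpha_t(r_t)$ over these requests is at most $A$ plus $C\lambda$
times the distance traveled by the server. Summing over the $h$ servers,
\[
(1-4\delta)\sum_{t\text{ good}}\alpha_t(r_t)\le hA+C\lambda\,\OPT_h(\sigma).
\]
By (a), the expectation of the left side is at least
$(1-5\delta)\E\sum_t\alpha_t(r_t)$. Hence~\eqref{eq:dual} is at most
$2C\lambda\,\E\,\OPT_h(\sigma)$.
\end{proof}

The next lemma combines superadditive thresholds, as in~\cite{BCLLM18}, with
hysteresis, as used by Coester and Cosson~\cite{CC26}.

\begin{lemma}\label{lem:round}
Let $0<\delta\le1/10$. On a finite tree, a fractional online algorithm of mass
$\kappa$ yields a deterministic one with any number $k\ge\kappa/(1-2\delta)$ of
servers and at most $2/\delta$ times the cost.
\end{lemma}

\begin{proof}
For a vertex $v$, let $x(v)$ now denote the mass in its subtree. For $i\ge1$, put
$i^-=(1-2\delta)i+\delta$ and $i^+=i^-+\delta$. For each $v\ne o$ we maintain the
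number $y(v)$ of servers in its subtree, initially $0$. After each fractional move
we change $y(v)$ as little as possible to ensure, for all $i\ge1$, that $y(v)\ge i$
if $x(v)\ge i^+$, and $y(v)<i$ if $x(v)<i^-$.

These numbers describe a configuration that serves $r_t$, provided that
$y(v)\ge S$ for all $v$. Here $y(o)=k$, and $S$ is the sum of $\one[v=r_t]$ and the
values $y(w)$ of the children $w$ of $v$. A summand of value $i\ge1$ accounts for
mass at least $i^-$. At the root this gives $S\le\kappa/(1-2\delta)\le k$. Let
$v\ne o$. If at least two summands are positive, then $x(v)\ge S^+$. If only
$\one[v=r_t]$ is positive, then $x(v)\ge1=1^+$. If only one $y(w)$ is positive,
then $y(v)\ge y(w)$, because the update rule is monotone and $x(v)\ge x(w)$ at all
times.

Whenever $y(v)$ rises from below $i$ to at least $i$, the mass $x(v)$ has completed
a new upward crossing of $[i^-,i^+]$. These intervals are disjoint and have length
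$\delta$. So the movement away from the root is at most $1/\delta$ times the
fractional cost, and the total movement is at most twice that.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $\delta=\epsilon/14$, so that $h/((1-5\delta)(1-2\delta))\le(1+\epsilon)h\le k$.
Any finite set of request sequences uses a finite subset of $X$, and can be padded
to a common length by repeating last requests. Lemmas~\ref{lem:frac}
and~\ref{lem:round} give a lazy deterministic algorithm that is strictly
$O(\delta^{-4}\log(2\min\{n,\Delta\}))$-competitive on this set.

A lazy algorithm chooses one of $k$ servers for each history, so these algorithms
form a compact product space. The guarantee on one sequence is a closed condition,
and we have shown that any finitely many of these conditions can be met. Hence one
algorithm meets them all.
\end{proof}

\section{Proof of the lower bound}

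By \emph{the walk} on $\{1,\dots,n\}$ we mean the following Markov chain. The start
$W_1$ is uniform. Then $W_{t+1}=W_t+\xi_t$ for independent uniform signs $\xi_t$,
except that a step leaving the range is replaced by staying put. The walk is
stationary and reversible. We use the following fact.
\begin{quote}
$(*)$ From any start and over any number of steps, the expected numbers of visits
to $z$ and to $z+1$ differ by at most $2$.
\end{quote}
Indeed, their difference is twice the expected net number of crossings from $z$ to
$z+1$.

The next lemma shows that, knowing the future, one can bias a mass distribution
towards the walk at a cost of only $O(1/\log n)$ per step. The norm refers to a path
with unit edges.

\begin{lemma}\label{lem:block}
There are constants $\beta\in(0,1)$ and integers $C_2,D_0\ge2$ with the following
property. Let $D\ge D_0$, $n=2^D$ and $T=C_2Dn^2$. There are random functions
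$y_0,\dots,y_{T+1}\colon\{1,\dots,n\}\to[1/2,3/2]$, depending on the whole walk,
each with sum $n$ and with $y_0=y_{T+1}=1$, such that
\[
\sum_{t=1}^{T+1}\|y_t-y_{t-1}\|\le\frac{CT}D
\qquad\text{and}\qquad
\frac1T\sum_{t=1}^T\E\,\frac1{y_t(W_t)}\le1-\beta .
\]
\end{lemma}

\begin{proof}
\textbf{Virtual time.}
Give the path edges of length $2^{10}$ and root it at $1$. Take as requests the
reversed walk $W_T,\dots,W_1$, and as $V$ the conditional expected number of
remaining visits, including the current one. By $(*)$ this is a price process, and
its drift is the indicator of the current request. Apply Lemma~\ref{lem:main} with
$\delta=1/10$ and $\lambda=C_2D$, so that $T=\lambda n^2$.

Return to forward time, and divide the labels by $C\lambda$ for a suitable $C\ge1$.
We obtain labels $p_t$ and a notion of goodness that depend only on
$W_1,\dots,W_t$ and the independent order. For good $t<t'$,
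\begin{equation}\label{eq:spread}
p_{t'}-p_t\ge c/\lambda-|W_t-W_{t'}|.
\end{equation}
Good labels lie in $[0,A/\lambda+n]$, where $A$ counts the visits to $1$ and
$\E A=\lambda n$. Call $t$ \emph{useful} if it is good and $p_t\le16n$. By (a) and
Markov's inequality, at least $T/2$ rounds are useful in expectation.
By~\eqref{eq:spread}, a rectangle with sides $a,b\ge1$ contains at most
$C\lambda ab$ of the useful points $(W_t,p_t)$.

Put $G_0=0$, $G_{T+1}=16n$, and for $1\le t\le T$,
\[
G_t(x)=\max\big(\{0\}\cup\{p_\tau-|x-W_\tau|:\tau\le t\text{ useful}\}\big).
\]
Then $G_t$ is adapted, $1$-Lipschitz and nondecreasing in $t$.
By~\eqref{eq:spread}, $G_t(W_t)=p_t$ for useful $t$.

For a smooth function $H$ on $\Omega=[0,n]\times[0,16n]$ that vanishes on the
boundary, define
\[
f_t(x)=H(x,G_t(x)),\qquad g_t(z)=f_t(z)-f_t(z-1),\qquad
\Gamma(H)=\sum_{t=1}^Tg_t(W_t).
\]
Each $g_t$ has sum zero, and $g_0=g_{T+1}=0$. If $H$ is $\frac12$-Lipschitz, then
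$|g_t|\le1$ and
\begin{equation}\label{eq:move}
\sum_t\|g_t-g_{t-1}\|=\sum_{x=1}^{n-1}\sum_t|f_t(x)-f_{t-1}(x)|\le8n^2 .
\end{equation}
We will find such an $H$, depending on the whole walk, with
$\E\Gamma(H)\ge\gamma T$ for a constant $\gamma\in(0,1)$. Then
$y_t=1+\gamma g_t/4$ proves the lemma with $\beta=\gamma^2/8$, by~\eqref{eq:move}
and the inequality $1/(1+x)\le1-x+2x^2$ for $|x|\le1/2$.

\medskip\noindent\textbf{One square.}
Fix a small constant $\nu>0$ and a smooth $\psi\colon[0,1]^2\to[0,1]$ that vanishes
near the boundary and equals $1$ on $[\nu,1-\nu]^2$. Let $S\subseteq\Omega$ be a
dyadic square of \emph{level} $j$, meaning of side $2^j$. Let $\psi_S$ be the copy
of $\psi$ on $S$, multiplied by $2^j$. The \emph{core} of $S$ is the copy of
$[\nu,1-\nu]^2$. We use the levels $j_0\le j\le D$, where $j_0$ is least with
$\nu2^{j_0}\ge1$. We choose $\nu$ so small that, at each level, at most $T/4$
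useful points lie outside the cores.

Take $H=\psi_S$. Put $F_t(z)=\sum_{x=0}^{z-1}f_t(x)$ and
$m_t=f_t(W_t)+f_t(W_t-1)$. Since $f_t(0)=f_t(n)=0$,
\[
2\big(F_t(W_{t+1})-F_t(W_t)\big)=g_t(W_t)+\xi_tm_t .
\]
Sum this over $t\le T$. As $F_0=F_{T+1}=0$, the left side sums to
$-2\sum_{t=1}^{T+1}(F_t-F_{t-1})(W_t)$. In absolute value this is at most
$2\sum_{x,t}|f_t(x)-f_{t-1}(x)|\le C4^j$. Therefore
\begin{equation}\label{eq:gain}
|\Gamma(\psi_S)+M_S|\le C4^j,\qquad\text{where }M_S=\sum_t\xi_tm_t .
\end{equation}
Let $M'_S$ be the sum of $\xi_t$ over the useful $t$ with $(W_t,p_t)$ in the core
of $S$. Both $M_S$ and $M'_S$ are martingale sums. Choose $S$ uniformly among the
$16n^2/4^j$ squares of level $j$, and put $Y=M_S/(\sqrt\lambda4^j)$ and
$Y'=M'_S/(\sqrt\lambda2^j)$. We have three moment bounds.
\begin{itemize}
\item $\E Y^2\le C$, since $m_t\le2^{j+1}$ and each $t$ has $m_t\ne0$ for at most
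two squares.
\item $\E Y'^4\le C$ by Burkholder's inequality, since $M'_S$ has at most
$C\lambda4^j$ terms.
\item $\E[YY']\ge1/64$, since $m_t\ge0$ always, $m_t\ge2^j$ for every $t$ counted
in $M'_S$, and the cores contain at least $T/4$ useful points in expectation.
\end{itemize}
H\"older's inequality gives
$\E|YY'|\le(\E|Y|)^{1/2}(\E Y^2)^{1/4}(\E Y'^4)^{1/4}$, and so $\E|Y|\ge c$.

\medskip\noindent\textbf{All squares.}
We now follow~\cite{AKT84}. Let $\sigma_S$ be the sign of $\Gamma(\psi_S)$. Let
$P_j$ be the sum of $\sigma_S\nabla\psi_S$ over all squares of level at least $j$.
For $S$ of level $j$, let $P(S)$ be the average of $P_j$ over $S$. The gradient of
each bump has mean zero on its square. So, for every fixed outcome of the walk,
$P(S)$ is a martingale along the squares containing a uniform point of $\Omega$,
and it starts at $0$. The oscillation of $P_j$ on a square of level $j$ is at most
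$C\sum_{i\ge j}2^{j-i}\le C$. Hence this martingale has bounded increments.

\emph{Keep} a square if $|P|\le K\sqrt D$ holds for it and for all squares that
contain it. By Doob's inequality, at most a fraction $C/K^2$ of each level is not
kept. For a large constant $K$, the Cauchy--Schwarz inequality then gives
$\E\big[|Y|\one[S\text{ kept}]\big]\ge c$. Let
$H_0=\sum_{S\text{ kept}}\sigma_S\psi_S$. At any point, $\nabla H_0$ equals $P_j$
for the level $j$ of the smallest kept square containing it. So $H_0$ is
$(K\sqrt D+C)$-Lipschitz. By~\eqref{eq:gain}, for large $D$,
\[
\E\Gamma(H_0)=\E\sum_{S\text{ kept}}|\Gamma(\psi_S)|
\ge(D-j_0)\cdot16n^2\cdot(c\sqrt\lambda-C)\ge cDn^2\sqrt\lambda .
\]
Thus $H=H_0/(4K\sqrt D)$ is $\frac12$-Lipschitz, and
$\E\Gamma(H)\ge cT\sqrt{D/\lambda}\ge\gamma T$.
\end{proof}

Nesting $O(\log D)$ walks amplifies this constant bias until a $1/D$ fraction of
the leaves can hold almost all requests.

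\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Fix a constant $\mu>0$ with $e^\mu(1-\beta)\le e^{-\mu}$. For a large integer $D$,
put $q_0=\lceil(\ln D)/\mu\rceil$ and $q=2q_0$. For $1\le i\le q$, let
\[
D_i=D_0+\big\lceil De^{-\mu|i-q_0|/2}\big\rceil,\qquad n_i=2^{D_i},\qquad
T_i=C_2D_in_i^2 .
\]
Then $\sum_iD_i=O(D)$. Put $w_q=1$ and $w_{i-1}=w_iT_i/n_i$, so that
$w_{i-1}\ge2n_iw_i$.

\medskip\noindent\textbf{The tree and the requests.}
A level-$i$ path has $n_i$ vertices and edges of length $6w_i$. Join $o$ to the
first vertex of a level-$1$ path by an edge of length $6w_0$. For $i<q$, every
vertex of a level-$i$ path is also the first vertex of its own level-$(i+1)$ path.
Every vertex of a level-$q$ path is the center of a star with $D$ leaves at
distance $1$. The metric consists of $o$ and these leaves, and a star has an address
$(z_1,\dots,z_q)$. The leaves whose addresses extend $(z_1,\dots,z_i)$ are within
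distance $7w_i$ of the corresponding vertex. The number $M$ of leaves and the
aspect ratio are both $2^{O(D)}$.

A \emph{run of level $q+1$} requests the leaves of one star, once each. A \emph{run
of level $i\le q$} at $(z_1,\dots,z_{i-1})$ draws a fresh walk $W_1,\dots,W_{T_i}$
on $\{1,\dots,n_i\}$. For each $t$ in turn, it performs a run of level $i+1$ at
$(z_1,\dots,z_{i-1},W_t)$. The input is one run of level $1$. A run of level $i+1$
requests each leaf below it $w_i$ times in expectation. In particular, the input
has length $N=Mw_0$.

\medskip\noindent\textbf{Online cost.}
Let $V_t(z)$ be the expected number of requests to $z$ at times $t$ and later, given
$r_1,\dots,r_t$. We check that $V_t$ is $1$-Lipschitz.

The rest of a run of level $i+1$ requests any leaf at most $4w_i$ times in
expectation. This is clear for $i=q$. For $i<q$, $(*)$ and induction give the bound
$(T_{i+1}/n_{i+1}+2n_{i+1})w_{i+1}+4w_{i+1}\le4w_i$. In particular
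$V_t\le4w_0$, while $V_t(o)=0$. Two leaves of one star differ in value by at most
$1$. Suppose that the addresses of two leaves first differ in coordinate $i$. Runs of
level $i$ that have not started contribute equally to both. By $(*)$, the run in
progress contributes a difference of at most $2w_i|z_i-z'_i|+4w_i$. This is at most
the distance between the leaves.

The drift of $V$ is the indicator of $r_t$. If $Z_t$ is the position of one online
server after request $t$, and $V_1(Z_0)=0$, then
\[
\E\sum_t\one[Z_t=r_t]=\E\sum_t\big(V_t(Z_t)-V_{t+1}(Z_t)\big)
=\E\sum_t\big(V_t(Z_t)-V_t(Z_{t-1})\big)\le\E\sum_td(Z_{t-1},Z_t).
\]
Summing over servers, every randomized online algorithm pays at least $N$ in
expectation, however many servers it has.

\medskip\noindent\textbf{Offline cost.}
Let $\gamma_i=\min\{1,e^{-\mu(q_0-i)}\}$, so that $\gamma_0\le1/D$. Start with
server mass $\gamma_0$ on every leaf. When a run of level $i$ begins, all leaves
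below it have the same mass $\theta$. If $\theta\ge\gamma_i$, the run does not
redistribute mass at its own level. Otherwise it uses the functions $y_t$ of
Lemma~\ref{lem:block}: before step $t$ it puts mass $\theta y_t(z)$ on each leaf
below its vertex $z$, and at its end it restores the masses to $\theta$.

Moving a unit of mass from a leaf below $z$ to a leaf below $z'\ne z$ costs at most
$Cw_i|z-z'|$. The number of requests in one step is $w_i$ times the number of leaves
below a vertex. So the redistribution costs at most $C\theta/D_i$ per request of the
run.

For a uniformly random request, let $\theta_i$ be the mass per leaf at the start of
the run of level $i+1$ that contains it. Then $\theta_0=\gamma_0$. If
$\theta_{i-1}\ge\gamma_i$, then $\theta_i=\theta_{i-1}$. Otherwise $\theta_i$ is
$\theta_{i-1}$ times an independent factor $y$ with $\E[1/y]\le1-\beta$. For
$i\le q_0$ this gives
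\[
\E[\gamma_i/\theta_i]\le1+e^{-\mu}\,\E[\gamma_{i-1}/\theta_{i-1}],
\]
so $\E[1/\theta_{q_0}]\le C$. For $i>q_0$, the quantity
$\E\big[\theta_i^{-1}\one[\theta_i<1]\big]$ shrinks by a factor $1-\beta$ with each
level, so $\Pr[\theta_i<1]\le Ce^{-\mu(i-q_0)}$. In both ranges
$\E\big[\theta_{i-1}\one[\theta_{i-1}<\gamma_i]\big]\le Ce^{-\mu|i-q_0|}$. The
expected cost of all redistributions is therefore at most
\[
N\sum_{i=1}^q\frac{Ce^{-\mu|i-q_0|}}{D_i}\le\frac{CN}D .
\]
A request is not covered by this mass only if $\theta_q<1$, which has probability
at most $C/D$. One extra server in each star serves such requests at cost at most
$2$ each. We use at most $3M/D$ servers in all. Bringing them from $o$ and back
costs at most $CMw_0/D=CN/D$.

The offline problem is a minimum-cost flow problem with integral
data~\cite{CKPV91}, so fractional solutions are no cheaper than integral ones. Hence
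$\E\,\OPT_h\le CN/D$ whenever $h\ge3M/D$.

\medskip\noindent\textbf{Conclusion.}
For large $h$, choose $D=\Theta(\log h)$ so that both $3M/D$ and twice the aspect
ratio are at most $h$. Glue infinitely many copies of the tree at $o$, and repeat
the input, each time in a new copy. A lazy algorithm has no server in a new copy.
Extending $V$ by zero outside that copy, we see that it pays at least $N$ per
repetition in expectation, against $CN/D$ for the optimum. So the ratio is
$\Omega(D)=\Omega(\log h)$. For bounded $h$ the claim is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infty}]
The proof of Theorem~\ref{thm:main}(ii) applies unchanged to infinitely many online
servers. With $h=\lfloor\Delta\rfloor$ it gives the lower bound. For the upper
bound we use the following result of~\cite{CKL17}. Suppose that for every $h$ there
is a $k$ such that the $(h,k)$-server problem on $X$, with all servers starting at
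$o$, has a strictly $\rho$-competitive deterministic algorithm. Then so does the
$\infty$-server problem with source $o$. Theorem~\ref{thm:main}(i) with
$\epsilon=1$ verifies the hypothesis for $\rho=O(\log\Delta)$.
\end{proof}

\section{Conclusions}

On trees of polynomial aspect ratio, a constant fraction of extra servers brings
the deterministic ratio down from $h$ to $\Theta(\log h)$. Neither randomization nor
any further number of servers improves it by more than a constant factor.

We conjecture that $\Theta(\log h)$ is the answer for $k\ge(1+\epsilon)h$ on all
trees, and perhaps on all metrics, but we have not proved this. The parameters $n$
and $\Delta$ enter our upper bound only through~\eqref{eq:K}. Replacing them by $h$
seems to require representatives that follow moving clusters of servers. The tree
structure is used in the rounding, and in comparing two requests through their
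common ancestor. In a general metric one would have to control many directions at
once. It would also be interesting to find an explicit and efficient algorithm, and
the right dependence on $\epsilon$.

\end{document}
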